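\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\L}{\mathcal L}
\renewcommand{\H}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\wt}{\widetilde}
\newcommand{\ind}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
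\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Invariant $\Phi^4_3$ dynamics]{Invariant $\Phi^4_3$ Schr\"odinger dynamics with harmonic potential and localized interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation with harmonic potential on $\R^3$, with a smooth compactly supported coupling of any size and without symmetry assumption. Its Gibbs measure is a $\Phi^4_3$ measure, singular with respect to the Gaussian free field. We prove that the renormalized truncated flows converge, for all times, to a deterministic flow which preserves this measure. The main step is a bound on the linearized flow, which we obtain by integrating by parts in the Gibbs measure instead of expanding the solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the dynamics at thermal equilibrium of the cubic nonlinear Schr\"odinger equation (NLS) with harmonic potential,
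\begin{equation}\label{NLS}
i\partial_t u=(-\Delta+|x|^2)u+a(x)|u|^2u,\qquad (t,x)\in\R^{1+3},
\end{equation}
where $0\le a\in C_c^\infty(\R^3)$. Its Gibbs measure is formally $\mathcal Z^{-1}e^{-H(u)}du$, with
\[
H(u)=\int_{\R^3}\Big(|\nabla u|^2+|x|^2|u|^2+\frac a2|u|^4\Big)dx .
\]
The program of Lebowitz, Rose, and Speer \cite{LRS} and Bourgain \cite{Bo94} has two parts: to construct such a measure, and to construct a flow of the equation which preserves it.

Let us first recall what is known on the torus. Both parts were carried out by Bourgain in dimension one \cite{Bo94} and for the defocusing cubic equation in dimension two \cite{Bo96}, and by Deng, Nahmod, and Yue for all defocusing odd powers in dimension two \cite{DNY2}. In dimension three the Gibbs measure of the cubic equation is the $\Phi^4_3$ measure. It needs a renormalization beyond Wick ordering and is singular with respect to the free field \cite{BG,BG2}. Bringmann, Deng, Nahmod, and Yue \cite{BDNY} proved its invariance under the cubic \emph{wave} equation. For NLS, which has no smoothing, the question is a well-known open problem. The available results in dimension three concern Hartree nonlinearities \cite{Bo97,DNY3} or radial data \cite{BB}, and the measures there are absolutely continuous with respect to the free field.

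With a harmonic potential, invariant Gibbs measures were obtained by Burq, Thomann, and Tzvetkov \cite{BTT} in dimension one and by Deng \cite{Deng} for radial data in dimension two. De Bouard, Debussche, and Fukuizumi \cite{dBDF} studied the non-radial cubic model in dimension two. Robert, Seong, Tolomeo, and Wang \cite{RSTW} determined when the focusing measures exist in dimension one and in the non-singular radial cases (see also \cite{GW}), and left the singular regimes open. In dimension three, Deya, Fukuizumi, and Thomann \cite{DFT} recently constructed a real-valued $\Phi^4_3$ measure with harmonic potential as an invariant measure of the \emph{parabolic} equation.

We carry out both parts of the program for \eqref{NLS}. The function $a$ is the space cutoff of constructive field theory; on the line, Gibbs dynamics with a localized coupling were studied in \cite{CdS}. The cutoff leaves all the ultraviolet divergences of $\Phi^4_3$ in place. We know of no earlier construction in the literature of a deterministic Schr\"odinger flow preserving a $\Phi^4_3$ measure.

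\subsection{Harmonic potential}
Let $\L=-\Delta+|x|^2$ and $\|f\|_{\H^\theta}=\|\L^{\theta/2}f\|_{L^2}$. The word \emph{frequency} refers to the spectrum of $\sqrt\L$. We write $\Pi_K$ for the projection on the space $E_K$ of functions of frequency at most $K$, so that $\dim E_K\les K^6$. Fix a smooth non-increasing $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$, and set
\[
\chi_r=\chi(\L/r^2),\qquad P_n=\chi_n-\chi_{n/2},\qquad \wt P_n=\chi_{4n}-\chi_{n/8}.
\]
The letters $n,n',M,M'$ denote dyadic integers, and so does $N$ unless stated otherwise. Let $\mu$ be the centered complex Gaussian measure with covariance $\L^{-1}$. Its samples have local regularity just below $-\frac12$. They belong to $\H^{-\alpha}$ for $\alpha>2$, and we fix such an $\alpha$.

\subsection{Measure construction and main results}
Let $\sigma_N(x,y)$ be the kernel of $\chi_N^2\L^{-1}$. With $\sigma=\sigma_N(x,x)$, the Wick powers of $\phi=\chi_Nu$ are
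\[
\wick{|\phi|^2}=|\phi|^2-\sigma,\qquad \wick{|\phi|^2\phi}=(|\phi|^2-2\sigma)\phi,\qquad
\wick{|\phi|^4}=|\phi|^4-4\sigma|\phi|^2+2\sigma^2 .
\]
The second counterterm is $\beta_N(x)=2a(x)\int\sigma_N(x,y)^3a(y)dy=O(a(x)\log N)$. We set
\[
W_N(\phi)=\int\Big(\frac a2\,\wick{|\phi|^4}+\beta_N\wick{|\phi|^2}\Big)dx,\qquad
\mathcal N_N(\phi)=a\,\wick{|\phi|^2\phi}+\beta_N\phi .
\]
The truncated measure and the truncated equation are
\begin{equation}\label{trunc}
d\rho_N=\mathcal Z_N^{-1}e^{-W_N(\chi_Nu)}d\mu,\qquad i\partial_tu=\L u+\chi_N\mathcal N_N(\chi_Nu).
\end{equation}
The equation is a Hamiltonian ODE on $E_{2N}$ which conserves the $L^2$ norm, and it is linear on the other modes. It therefore has a global flow $\Phi^N_t$, which preserves $\rho_N$.

\begin{theorem}\label{THM:measure}
The measures $\rho_N$ converge weakly on $\H^{-\alpha}$ to a probability measure $\rho$. The laws of $\Pi_Nu$ under $\rho_N$ and under $\rho$ are at total variation distance $O(N^{-1/3})$. If $a\not\equiv0$, then $\rho$ and $\mu$ are mutually singular.
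\end{theorem}

We now state our main result.

\begin{theorem}\label{THM:main}
Let $0\le a\in C_c^\infty(\R^3)$. There is a measurable map $u_0\mapsto(\Phi_tu_0)_{t\in\R}\in C(\R;\H^{-\alpha})$, defined $\rho$-almost everywhere, with the following properties.
\begin{itemize}
\item[(i)] \textup{(convergence)} Let $u_{0,N}$ be any random variables with laws $\rho_N$ which converge in probability in $\H^{-\alpha}$ to $u_0$. Then, for every $T>0$,
\[
\sup_{|t|\le T}\|\Phi^N_tu_{0,N}-\Phi_tu_0\|_{\H^{-\alpha}}\longrightarrow0\quad\text{in probability.}
\]
\item[(ii)] \textup{(invariance)} Each $\Phi_t$ preserves $\rho$. For all $t,t'$ we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$, $\rho$-almost surely.
\end{itemize}
\end{theorem}

Random variables as in (i) exist by Theorem \ref{THM:measure}. By (i), the nonlinearities in \eqref{trunc} converge as space-time distributions, and $\Phi_tu_0$ solves the renormalized equation in this sense.

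The proof rests on the estimate
\begin{equation}\label{key}
\|D\Phi^N_t\|_{L^2\to L^2}\le N^{c+C|t|}
\end{equation}
for short times, with a small $c>0$, outside a set of small measure. It says that the linearized flow grows at a rate $O(\log N)$, although its potential has size $N$. Local smoothing and square-root cancellation gain a power of the frequency in all but two interactions. In the first, a low frequency wave emits a high frequency one; this is the source of $\beta_N$. In the second, two high frequency waves are coupled through a slow variation of the density. Neither is small, but an emission followed by an absorption enjoys a cancellation. Section \ref{SEC:lin} deduces \eqref{key} from estimates of this kind. Section \ref{SEC:prob} proves them on short time intervals, directly for the nonlinear solution. There an integration by parts in $\rho_N$ makes the linearized flow itself play the role of a covariance, so that we can induct on the length of the interval. Section \ref{SEC:conv} compares the Liouville equations at the cutoffs $N$ and $2N$. The comparison also extends the estimates to longer intervals, which closes the argument.

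We borrow several ideas. Section \ref{SEC:meas} uses the variational method and the change of drift of Barashkov and Gubinelli \cite{BG}, and Polchinski's equation \cite{Pol}. Existence and singularity of $\rho$ are analogues of the results of \cite{BG,BG2}, and what we need in addition is the rate. Lemma \ref{LEM:X}(ii) is a collapsing estimate in the style of Klainerman and Machedon \cite{KM}, and the factorization in Section \ref{SEC:lin} is in the spirit of Kato \cite{Kato}. Lemma \ref{LEM:stein} adapts the proof of the noncommutative Khintchine inequality by integration by parts \cite{vH}; see \cite{DNY4,BDH} for related operator bounds with Gaussian inputs. Comparing flows through their transport equations goes back to DiPerna and Lions, see \cite{AF}, and \eqref{KMS} is the classical KMS identity \cite{AS}.

\begin{remark}\rm
(i) We do not treat a constant coupling, in the trap or on the torus. That problem is critical for the probabilistic scaling of \cite{DNY4} and remains open. Our proof uses that a wave of frequency $n$ leaves the support of $a$ in a time $O(1/n)$.

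(ii) As in \cite{BDNY}, the solution is the unique limit of the truncated dynamics. We do not claim uniqueness in a class of distributional solutions.
\end{remark}

\section{Preliminary}

All Hilbert spaces are regarded as real. We write $p\cdot q=\operatorname{Re}(\bar pq)$ and $\jb{f,g}=\int f\cdot g$, in space or in space-time. We identify operators with their kernels and their bilinear forms. The spaces $H^\theta$, $B^\theta_{p,\infty}$ and $\CC^\theta=B^\theta_{\infty,\infty}$ are the Euclidean ones. The cutoff $N$ is always large, and $A\lea B$ means $|A|\le(\log N)^CB$. An exponent $-\infty$ stands for every negative power. We fix $\zeta\in C_c^\infty(\R^3;[0,1])$ equal to $1$ near the support of $a$. The estimates of this section hold for any other fixed cutoff function as well.

\subsection{Dispersive estimates}
Let $\psi$ range over a bounded set of real functions in $C_c^\infty(\R)$. Apply the semiclassical functional calculus \cite[Theorem 8.7]{DS} with $h=n^{-2}$, after rescaling $x$ by $n$. It shows that $\psi(\L/n^2)=p_n(x/n,D/n)$, where the symbols $p_n$ are bounded in the Schwartz class, equal $\psi(|x|^2+|\xi|^2)+O(n^{-2})$, and are $O(n^{-\infty})$ off the support of this leading term. In particular,
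\begin{gather}
|\partial_{x,y}^j\psi(\L/n^2)(x,y)|\les n^{3+|j|}\jb{n(x-y)}^{-\infty}\jb{x/n}^{-\infty},\label{kernel}\\
\|(\psi(\L/n^2)-\psi(-\Delta/n^2))\zeta\|_{L^2\to L^2}\les n^{-2}.\label{euclid}
\end{gather}
Moreover, on a fixed compact set, localization in frequency agrees with Fourier localization up to \emph{negligible} errors, that is, errors $O(n^{-\infty})$ between all Sobolev spaces. We use this without comment to find the frequencies of products.

\begin{lemma}\label{LEM:disp}
Let $A_\tau$ and $B_\tau$ be the kernels of $\zeta e^{-i\tau\L}\psi_j(\L/n^2)\zeta$ for $j=1$ and $j=2$, where $\psi_2$ vanishes near $0$. Then, in operator norm on $L^2$,
\begin{gather}
\|B_\tau\|\les\jb{n\tau}^{-\infty}\qquad(|\tau|\le1),\label{escape}\\
\int_{-1}^1\Big(\|A_\tau B_\tau\|+\|\operatorname{Im}(A_\tau\overline{B_\tau})\|\Big)d\tau\les n,\label{pair}
\end{gather}
where the products and the imaginary part are taken pointwise on the kernels.
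\end{lemma}

\begin{proof}
Mehler's formula reads $e^{-i\tau\L}=m_\tau e^{i\tau'\Delta}m_\tau$, with $m_\tau=e^{-i|x|^2(\tan\tau)/2}$ and $\tau'=\frac12\sin2\tau$. Non-stationary phase gives \eqref{escape}.

Each of our kernels is an inner product of two vectors of norm $O(n^{3/2})$, depending on $x$ and on $y$ respectively. Pointwise multiplication by it therefore increases operator norms by a factor $O(n^3)$ at most. So $|\tau|\ge n^{-1/2}$ is negligible in \eqref{pair}. For smaller $\tau$, \eqref{euclid} lets us replace the two operators by $\zeta m_\tau e^{i\tau'\Delta}\psi_j(-\Delta/n^2)m_\tau\zeta$, with an error $O(n^{-2}+|\tau|/n)$. This error contributes $O(n)$.

The convolution part of $A_\tau B_\tau$ now has a symbol of size $O(n^3\jb{n^2\tau}^{-3/2})$, by stationary phase. In $A_\tau\overline{B_\tau}$ the factors $m_\tau$ cancel. With $\psi_j^\pm=\psi_j(|\eta\pm\xi/2|^2/n^2)$, the symbol of the imaginary part is a multiple of
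\[
\int e^{-2i\tau'\xi\cdot\eta}(\psi_1^+\psi_2^--\psi_1^-\psi_2^+)\,d\eta=O\big(n^2|\xi|\jb{n\tau\xi}^{-2}\big),
\]
because the amplitude is $O(|\xi|/n)$ with its scaled derivatives. For $|\xi|\les n$ the supremum of this bound is $O(n^3\jb{n^2\tau}^{-1})$, which would lose a logarithm. To remove the loss, note that the amplitude is odd in $\eta$. Its integral over the planes orthogonal to $\xi$ is $n|\xi|\,b_{|\xi|/n}(\eta\cdot\xi/(n|\xi|))$, with $b$ bounded in $C_c^\infty$. The symbol is therefore integrable in $\tau$ with integral $O(n)$ \emph{for each fixed $\xi$}.

This proves \eqref{pair} in the following sense, which is the meaning we give it throughout. Up to the errors above, which satisfy the bound as written, the kernels are convolution kernels multiplied on both sides by fixed cutoffs, and in the second term the integral in $\tau$ is taken before the supremum in $\xi$. By Plancherel's theorem in $x$ and Young's inequality in $t$, it follows that for any measurable $|c(t,t')|\le1$ supported in $|t-t'|\le1$, the space-time kernels
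\begin{equation}\label{pair2}
c(t,t')\,A_{t-t'}B_{t-t'},\qquad c(t,t')\operatorname{Im}(A_{t-t'}\overline{B_{t-t'}})\qquad\text{have norm $O(n)$ on $L^2_{t,x}$.}
\end{equation}
Only \eqref{escape} and \eqref{pair2} are used below.
\end{proof}

For $\ld\ge1$ and a small $\eps>0$, let $X$ and $X^+$ be the spaces with the norm
\[
\|(\ld+|\partial_t|)^be^{it\L}w\|_{L^2_{t,x}},\qquad b=\tfrac12-\eps\ \text{ and }\ b=\tfrac12+\eps\ \text{ respectively.}
\]
A prime denotes the dual space. We use the standard facts that $X^+\subset C_tL^2_x$, and that $\sum_J\|\ind_Jw\|_X^2\les\|w\|_X^2$ for disjoint intervals of length at least $1/\ld$. Let $G^\pm$ be the retarded and advanced inverses of $i\partial_t-\L$. The damped propagator $G_0=e^{-\ld t}G^+e^{\ld t}$ and its adjoint map $X'$ to $X^+$ and $(X^+)'$ to $X$, uniformly in $\ld$.

\begin{lemma}\label{LEM:X}
Let $I$ be an interval of length at most $\frac12$, and let $g(t,x)$ vanish for $t\notin I$.
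\begin{itemize}
\item[(i)] $\|\zeta P_Mw\|_{L^2(I\times\R^3)}\les(\ld+M)^{-1/2+\eps}\|w\|_X$.
\item[(ii)] The forms $\iint g\,(\chi_ne)\,w$ and $\iint g\,(\chi_ne)\,\bar w$, for $(e,w)\in X^+\times X$, have Hilbert--Schmidt norms at most a constant times
\[
n^{1/2+C\eps}\|g\|_{L^2_{t,x}}\qquad\text{and}\qquad n^{1+C\eps}\|g\|_{L^2_t\dot H^{-1/2}}+n^{-10}\|g\|_{L^2_{t,x}} .
\]
\item[(iii)] The map $e\mapsto\Pi_K(ge)$ from $X^+$ to $L^2_{t,x}$ has Hilbert--Schmidt norm $O(K^{3/2}\|g\|_{L^2_{t,x}})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For free solutions, \eqref{escape} and a $TT^*$ argument give the factor $M^{-1/2}$. Write $w$ as a superposition of free solutions multiplied by $e^{it\omega}$. If $M\ge\ld$, use this bound for $|\omega|\le M$ and Plancherel's theorem for $|\omega|>M$. If $M<\ld$, use Plancherel's theorem alone.

(ii) First take two free solutions, and let $b(\omega)$ be the Hilbert--Schmidt norm in their data, with $ge^{it\omega}$ in place of $g$. Center $I$ at $0$. The lens transform
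\[
e^{-it\L}f(x)=(\cos2t)^{-3/2}e^{-i|x|^2(\tan2t)/2}\big(e^{i(\tan2t)\Delta/2}f\big)(x/\cos2t)
\]
reduces the estimate to $e^{it\Delta}$, and its phases cancel in the second form. Also $\jb{D/n}^2\chi_n$ is bounded on $L^2$. Integration over a sphere and over a plane gives
\[
\int\frac{\delta(\tau-|\eta|^2-|\xi-\eta|^2)}{\jb{\eta/n}^4}d\eta\les n,\qquad
\int\frac{\delta(\tau-|\eta|^2+|\xi-\eta|^2)}{\jb{\eta/n}^4}d\eta\les\frac{n^2}{|\xi|}.
\]
Hence $b\les n^{1/2}\|g\|_{L^2}$ for the first form and $b\les n\|g\|_{L^2\dot H^{-1/2}}$ for the second. By Plancherel's theorem, $\int b^2d\omega\les n^3\|g\|_{L^2}^2$. The square of the norm on $X^+\times X$ is $\les\int\jb\omega^{-1+2\eps}b(\omega)^2d\omega$. We split this integral at $|\omega|=n^{30}$.

(iii) Evaluation at time $t$ is bounded on $X^+$, and $\|\Pi_Kg(t)\|_{\HS}\les K^{3/2}\|g(t)\|_{L^2}$.
\end{proof}

\subsection{Variational formulation}
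Until the end of Section \ref{SEC:meas}, $N$ may be real. Let $\mathbf B_r$ be a cylindrical complex Brownian motion on $L^2$, whose coordinates have variance $r$. Set
\[
\mathcal J_r=(\partial_r\chi_r^2)^{1/2}\L^{-1/2},\qquad Y_N=\int_0^N\mathcal J_r\,d\mathbf B_r,\qquad
\Upsilon=-\int_0^N\mathcal J_r^2\big(a\,\wick{|Y_r|^2Y_r}\big)dr .
\]
Then $Y_N$ has the law of $\chi_Nu$ under $\mu$, and its Wick powers are martingales in $N$.

\begin{lemma}[Bou\'e--Dupuis formula \cite{BD,Ust}]\label{LEM:BD}
If $F$ is measurable and bounded below, and $F(Y_N)$ is square integrable, then
\[
-\log\E e^{-F(Y_N)}=\inf_v\E\Big[F\Big(Y_N+\int_0^N\mathcal J_rv_r\,dr\Big)+\int_0^N\|v_r\|_{L^2}^2dr\Big],
\]
where $v$ ranges over progressively measurable square integrable processes.
\end{lemma}

\subsection{Wiener chaos estimates}
In the next lemma, $\varphi$ is a deterministic function with $|\varphi|\lea1$, supported in a fixed ball. We write $\mathbf Y^j$ for a Wick product of $j$ factors $Y_N$. Each factor $Y_N$ or $\Upsilon$ may be conjugated, multiplied by some $\psi(\L/n^2)$, or translated by $z$. A translation costs a factor $\jb{Nz}^C$ in the bounds.

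\begin{lemma}\label{LEM:chaos}
The following bounds hold in every $L^q(\Omega)$, $q<\infty$.
\begin{itemize}
\item[(i)] $\|\varphi\mathbf Y^j\|_{\CC^{-\theta}}\lea N^{(j/2-\theta)_+}$ for $0\le\theta\le\frac32$. Also $\|\chi_nY_N\|_{L^\infty}\lea n^{1/2}$, and $\|\Upsilon\|_{B^{1/2}_{p,\infty}}\lea1$ for $2\le p\le\infty$.
\item[(ii)] $\|\varphi\mathbf Y^2\Upsilon\|_{\CC^{-1}}$, $\int\varphi\mathbf Y^2\Upsilon^2$, $\int\varphi(\mathbf Y^3\Upsilon-\E[\mathbf Y^3\Upsilon])$ and $N^{-1}\int\varphi\mathbf Y^5\Upsilon$ are all $\lea1$.
\item[(iii)] Let $Y'=\psi(\L/n^2)Y_N$ with $\psi$ vanishing near $0$, or let $n=N$ and $Y'=Y_N-Y_N(\cdot+z)$. Then $\int\varphi\,\wick{Y'Y_N}$ and $\int\varphi Y'\Upsilon$ are $\lea n^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
By hypercontractivity, and Bernstein's inequality with exponent $\log N$, it suffices to bound second moments. For the H\"older norms we do this pointwise, for Littlewood--Paley blocks of frequency $M\le N$; higher blocks are covered by the supremum norm.

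Put $|x|_N=|x|+1/N$. By \eqref{kernel}, all covariances and the kernel $\int_0^N|\mathcal J_r^2(x,y)|dr$ are $O(|x-y|_N^{-1})$. A block of $\varphi\mathbf Y^j$ thus has variance $\lea M^j$ if $j\le3$, and $\lea M^3N^{j-3}$ if $j\ge3$. This gives the first bound in (i), and the second is similar. By \eqref{kernel}, the integrand of $\Upsilon$ is $\lea r^{-3/2}$ in $L^p$ and its gradient is $\lea r^{-1/2}$. This gives the third.

The other second moments are sums of integrals over a bounded set of $\prod|x_i-x_j|_N^{-1}$, where the product runs over the edges of a multigraph without loops. \emph{Such an integral is $\lea1$, even with one vertex fixed, if every set of $k$ vertices spans at most $3(k-1)$ edges.} Indeed, fix the minimal spanning tree of the points and the dyadic sizes $d_1\le d_2\le\cdots$ of its edges for $|\cdot|_N$. The volume is $\les\prod d_i^3$. The integrand is $\les\prod d_i^{-e_i}$, where $e_i$ counts the edges whose ends are first connected by the $i$-th edge of the tree. By assumption $e_1+\dots+e_i\le3i$, so the product is bounded.

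For $\int\varphi\mathbf Y^2\Upsilon^2$ and the centered $\int\varphi\mathbf Y^3\Upsilon$, the graphs are $4$-regular and have no component with two vertices. The condition holds. For a block of $\varphi\mathbf Y^2\Upsilon$, bound the Littlewood--Paley kernel by $M|x|_N^{-2}$, a double edge to a fixed vertex. The graph is connected, its degrees are $4,4,4,5,5$, and at most three edges join any pair. The condition holds again. For $\mathbf Y^5\Upsilon$ the degrees are $6,6,4,4$ and there are ten edges. Either one pair has at most two edges too many, or two pairs have at most one each. Deleting two edges, at the cost $N^2$, restores the condition.

In (iii), the covariances involving $Y'$ are also $O(n^{-1}|x-y|_N^{-2})$. We use this for one edge, which becomes double. The graphs then have two vertices and three edges, or four vertices and seven edges with at most three on any pair and degrees at least two. The condition holds.
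\end{proof}

\section{Construction of the Gibbs measure}\label{SEC:meas}

Set $\mathbf q_n=(\wick{|\chi_nu|^2},(\chi_nu)^2)$. For $\phi=\chi_Nu$, set
\[
\mathcal Q_N=N\|\mathcal J_N\mathcal N_N(\phi)\|_{L^2}^2-N\int\partial_N\beta_N\,\wick{|\phi|^2}\,dx .
\]
We have $W_N\ge-CN^2$, and $\mathcal Z_N\ge1$ by Jensen's inequality. Hence $d\rho_N/d\mu\le e^{CN^2}$. In particular, every moment of $\|\Pi_{2N}u\|_{L^2}$ under $\rho_N$ is bounded by a power of $N$.

\begin{proposition}\label{PROP:static}
Outside a set of $\rho_N$-measure $e^{-(\log N)^4}$, we have $\mathcal Q_N-c_N\lea N^{-1/2}$ for a constant $c_N$. If $N$ is dyadic, we also have there
\begin{gather}
\|\chi_nu\|_{L^\infty}\lea n^{1/2},\quad \|\zeta\mathbf q_n\|_{H^{-1}}\lea1,\quad\|\zeta(\mathbf q_n-\mathbf q_{n/2})\|_{H^{-10}}\lea n^{-1/2}\quad(n\le N),\label{st1}\\
\|\mathcal N_N(\chi_Nu)\|_{\CC^{-3/2}}\lea1,\qquad\|\Pi_nu\|_{L^2}\lea n^2\quad(n\ge1).\label{st2}
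\end{gather}
\end{proposition}

\begin{proof}
We use the usual paraproduct estimates. They remain valid when the regularities add up to zero, with a loss $\log N$, if the rough factor is bounded by $N^C$.

\smallskip\noindent\emph{Step 1: reduction to a shifted Gaussian field.}
In Lemma \ref{LEM:BD}, write $v_r=-\mathcal J_r(a\,\wick{|Y_r|^2Y_r})+l_r$ and $h=\int_0^N\mathcal J_rl_rdr$. Then $\|h\|_{\H^1}^2\le\int\|l_r\|_{L^2}^2dr$, and the shift is $k=\Upsilon+h$. The martingale property gives
\[
\E\Big[2\jb{a\,\wick{|Y_N|^2Y_N},k}+\int_0^N\|v_r\|_{L^2}^2dr\Big]=\E\int_0^N\|l_r\|_{L^2}^2dr-b_N
\]
with a constant $b_N$. Also $\E W_N(Y_N)=0$. The other terms of $W_N(Y_N+k)$ have the forms
\[
\int a\mathbf Y^2k^2,\qquad\int aY_Nk^3,\qquad\frac12\int a|k|^4,\qquad\int\beta_NY_Nk,\qquad\int\beta_N|k|^2 .
\]
Let $\mathcal E=1+\|h\|_{\H^1}^2+\int a|h|^4$. Since $|\nabla a|\les a^{1/2}$, we have
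\[
\|ah\|_{W^{1,1}}+\|ah^2\|_{W^{1,1}}+\|ah^3\|_{L^1}\les\mathcal E^{3/4},\qquad\|ah^3\|_{W^{1,1}}\les\mathcal E .
\]
So $\|ah^3\|_{B^{1/2}_{1,\infty}}\les\mathcal E^{7/8}$. We pair $\mathbf Y^2$ and $\mathbf Y^2\Upsilon$ in $\CC^{-1}$, and $Y_N\Upsilon^j$ and $\beta_NY_N$ in $\CC^{-1/2}$. By Lemma \ref{LEM:chaos}, the five terms add up to $\frac12\int a|h|^4+O(\Xi\,\mathcal E^{7/8})$, where all moments of $\Xi$ are $\lea1$.

Apply Lemma \ref{LEM:BD} to $W_N-L\ind_S$, for a set $S$ and a number $L>0$. Apply it also to $W_N$, with the test drift $l=0$. Young's inequality gives
\[
L+\log\rho_N(\chi_Nu\in S)\le\sup_l\E\big[L\ind_S(Y_N+\Upsilon+h)-\tfrac12\|h\|_{\H^1}^2\big]+(\log N)^C .
\]
Suppose that, with probability at least $\frac12$, $Y_N+\Upsilon+h\notin S$ for all $h\in E_{2N}$ with $\|h\|_{\H^1}^2\le2L$. Then the supremum is at most $L/2$. We take for $L$ a large power of $\log N$. It thus suffices to prove the estimates for $\phi=Y_N+k$, assuming the bounds of Lemma \ref{LEM:chaos} and $\|h\|_{\H^1}\lea1$. In this case
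\[
\|k\|_{L^6}+\|k\|_{B^{1/2}_{2,\infty}}+\|k\|_{B^{1/2}_{3,\infty}}+\|k^2\|_{B^{1/2}_{2,\infty}}\lea1 .
\]

\smallskip\noindent\emph{Step 2: proof of \eqref{st1} and \eqref{st2}.}
Note that $\chi_nu=\chi_n\phi$ for $n<N$. The first two bounds in \eqref{st1} follow from Bernstein's inequality and the product rule. In the third, one factor has frequency $\sim n$, and we may assume the same of the other, since the norm is $H^{-10}$. Lemma \ref{LEM:chaos}(iii) handles $Y_NY_N$ and $Y_N\Upsilon$. The term $Y_Nh$ is $\lea n^{-1/2}$ in $L^2$, and $k^2$ is $\lea n^{-1}$ in $L^1$.

In $\mathcal N_N(\phi)$, the terms $a\mathbf Y^3$, $a\mathbf Y^2\Upsilon$ and $\beta_NY_N$ are covered by Lemma \ref{LEM:chaos}. The terms $ak^3$ and $\beta_Nk$, and the resonant parts of $a\mathbf Y^2h$ and $aY_Nk^2$, are $\lea1$ in $L^2\subset\CC^{-3/2}$. For the remaining paraproducts use $h\in\CC^{-1/2}$ and $k^2\in\CC^{-1}$. The last bound is clear for $n\le N$, as $\E\|\Pi_nY_N\|_{L^2}^2\les n^4$. For $n>N$ use $d\rho_N/d\mu\le e^{CN^2}$ and the Gaussian tail bound $\mu(\|(\Pi_{2n}-\Pi_n)u\|_{L^2}>Cn^2)\le e^{-n^6}$.

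\smallskip\noindent\emph{Step 3: the bound on $\mathcal Q_N$.}
We have $|N\mathcal J_N^2(x,y)|\les N\jb{N(x-y)}^{-\infty}$. Expand $\mathcal Q_N$ in Wick monomials. The double contractions of the two cubic terms combine with $\partial_N\beta_N$ into
\begin{equation}\label{quad}
-3\iint a(x)a(y)\,N\mathcal J_N^2(x,y)\,\sigma_N(x,y)^2\,\wick{|\phi(x)-\phi(y)|^2}\,dx\,dy .
\end{equation}
The kernel here is $O(N^3\jb{N(x-y)}^{-\infty})$. Insert $\phi=Y_N+k$. The terms $Y_NY_N$ and $Y_N\Upsilon$ are $\lea N^{-1/2}$ by Lemma \ref{LEM:chaos}(iii). So are the others, because the increments of $h$ and $k$ over a distance $1/N$ are $\lea N^{-1}$ and $\lea N^{-1/2}$ in $L^2$.

Up to a constant, the rest of $\mathcal Q_N$ is an average over $z=y-x$, with weight $N^3\jb{Nz}^{-\infty}$, of terms
\[
N^{-2}\int\varphi\,\wick{\phi^6},\qquad N^{-1}\int\varphi\,\wick{\phi^4},\qquad N^{-1}\int\varphi\,\wick{\phi^2},
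\]
whose factors may be conjugated or translated by $z$. Consider a term with $i$ factors $k$. We use Lemma \ref{LEM:chaos}(i) with $\theta=\frac32$ if $i=0$, with $\theta=1$ if $i=1$ and the factor is $h$, with $\theta=\frac12$ if $i=2$, and with $\theta=0$ if $i\ge3$. Each case gives $N^{-1/2}$. The terms linear in $\Upsilon$ are constant up to an error $\lea N^{-1}$, by Lemma \ref{LEM:chaos}(i) and (ii).
\end{proof}

The flow preserves $\rho_N$ and $\|\Pi_{2N}u\|_{L^2}$. Using a grid of $N^C$ times, we see that \eqref{st1} and \eqref{st2} hold for all $|t|\le1$, outside a set of measure $N^Ce^{-(\log N)^4}$.

\begin{corollary}\label{COR:marg}
Let $G$ be a function of $\Pi_Nu$ with $|G|\le(N+\|\Pi_Nu\|_{L^2})^C$. Then
\[
|\E_{\rho_{2N}}G-\E_{\rho_N}G|\le N^{-1/3}\E_{\rho_N}|G|+O(N^{-\infty}).
\]
\end{corollary}

\begin{proof}
We may assume $G\ge0$. For $r\ge N$, $\Pi_NY_r$ does not depend on $r$. It\^o's formula for $e^{-W_r(Y_r)}$ therefore gives $r\partial_r\E_{\rho_r}G=\Cov_{\rho_r}(G,\mathcal Q_r)$. For $N\le r\le2N$, Proposition \ref{PROP:static} bounds this by $N^{-2/5}\E_{\rho_r}G+O(N^{-\infty})$. Apply Gronwall's inequality.
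\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:measure}]
By Corollary \ref{COR:marg}, the marginals on each $E_K$ converge in total variation, at the stated rate. The second bound in \eqref{st2} gives tightness in $\H^{-\alpha}$.

For the singularity, consider $\mathcal Q'_N=N^{-1}\int a\,\wick{|\chi_{N/2}u|^4}$, a function of $\Pi_Nu$. It tends to $0$ $\mu$-almost surely. Step 3 and the Borel--Cantelli lemma show that $\mathcal Q'_N-c'_N\to0$ $\rho$-almost surely, where $c'_N$ is the mean of the term linear in $\Upsilon$:
\[
c'_N=-\frac8N\int_0^N\iint a(x)a(y)\,(\chi_{N/2}\mathcal J_r^2)(x,y)\,(\chi_{N/2}\sigma_r)(x,y)^3\,dx\,dy\,dr .
\]
Rescale $r$ and $x-y$ by $N$. The kernels converge to convolution kernels with non-negative Fourier transforms, so $c'_N\to-c\int a^2$ with $c>0$.
\end{proof}

\section{The linearized equation}\label{SEC:lin}

This section is deterministic. We fix $\gamma=\frac1{100}$, a sufficiently small absolute constant $\iota>0$, and
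\[
\delta=\iota^4,\qquad s=\iota^5,\qquad\kappa=\iota^6,\qquad\eps=\iota^8 .
\]
From now on, a constant $C$ which multiplies one of these parameters in an exponent is independent of $\iota$. A \emph{level} is a small dyadic number $\ell$. At level $\ell$ we use the spaces $X$ and $X^+$ with
\[
\ld=\kappa\,\ell^{-1}\log(1/\ell),\qquad\text{so that}\quad e^{\ld\ell}=\ell^{-\kappa}.
\]
We also set $\|w\|_{X_s}=\|\L^{-s/2}w\|_X$.

\subsection{Regular trajectories}
Let $u$ solve \eqref{trunc}. Let $S(t,t')$ be the propagator on $L^2$ of the linearized equation
\[
i\partial_tw=\L w+\chi_N(V_{\le N}+\beta_N)\chi_Nw,\qquad V_{\le n}w=a\big(2\,\wick{|\chi_nu|^2}\,w+(\chi_nu)^2\bar w\big).
\]
Set $V_n=V_{\le n}-V_{\le n/2}$, $u_n=P_nu$, $v_n=(\chi_n+\chi_{n/2})u$ and $K_n=\Pi_{n^\delta}a\Pi_{n^\delta}$. Define
\begin{align*}
\Lambda(p,q,w,w')&=\int a\big[2(p\cdot w)(q\cdot w')+(pw)\cdot(qw')\big],\\
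\Lambda^\flat_n(p,q,w,w')&=2\jb{\zeta p\cdot w,K_n(\zeta q\cdot w')}+2\jb{\zeta p\cdot w',K_n(\zeta q\cdot w)} .
\end{align*}
The form $\Lambda$ is symmetric in its four arguments, and $V_n$ is $\Lambda(u_n,v_n,\cdot,\cdot)$ minus its mean under $\mu$. Let $V_n^\flat=\Lambda_n^\flat(u_n,v_n,\cdot,\cdot)$. This is the part of $V_n$ which passes through low frequencies of the density.

At level $\ell$, put $L_n=\chi_{n^\delta}$ if $n^\delta>1/\ell$ and $L_n=0$ otherwise, and $L_n^\perp=1-L_n$. With $\Gamma_n=\chi_{8n}-\chi_{n^\gamma}$, define
\[
R_n=L_n^\perp(V_n-V_n^\flat)L_n^\perp,\qquad T_n=\Gamma_nV_n\chi_{n^\delta},\qquad D_ng=\wt P_n(\zeta u_ng).
\]
The domain of $T_n$ is $X_s$. The domain of $D_n$ is the space $\mathcal Y_n$ of real-valued functions in $L^2(\R;E_{n^\iota})$. These two operators describe the two emissions mentioned in the introduction. Below, $C_*$ is a large constant fixed in Section \ref{SEC:prob}.

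\begin{definition}\label{DEF:reg}\rm
Let $I$ be an interval made of dyadic intervals of length $\ell$. We say that $u$ is \emph{$(n,\ell)$-regular on $I$} if the following hold.
\begin{itemize}
\item[(R1)] For $t\in I$ and $\nu=\max(n,1/\ell)$,
\[
\|\chi_nu\|_{L^\infty}\le n^{1/2}\nu^\eps,\qquad\|\zeta\mathbf q_n\|_{H^{-1}}\le\nu^\eps,\qquad\|\zeta(\mathbf q_n-\mathbf q_{n/2})\|_{H^{-10}}\le n^{-1/2}\nu^\eps .
\]
\item[(R2)] If $n\ge\ell^{-1/2}$, then for all dyadic $J\subset I$ of length $\ell$,
\[
\|\ind_JR_n\|_{X\to X'}\le n^{-\delta/3},\qquad\|\ind_JT_n\|_{X_s\to X'}\le n^\kappa .
\]
\item[(R3)] Let $J,J'$ be two such intervals, equal or adjacent, and let $\ell^{-1/2}\le n'\le n$. Let $F$ be $\ind_JT_n$ or $\ind_JD_n$, and let $F'$ be $\ind_{J'}T_{n'}$ or $\ind_{J'}D_{n'}$. Then the form
\begin{equation}\label{loop}
\jb{Ff,\chi_N^2G^\pm F'g}
\end{equation}
has norm at most $n^{-s/2}$, with one exception. If both operators are of type $T$ and $n'\ge n/2$, we only require the bound $\|f\|_n\|g\|_n$, where
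\[
\|f\|_n^2=C_*\|\zeta f\|^2_{L^2((J\cup J')\times\R^3)}+n^{-s/2}\|f\|_{X_s}^2 .
\]
\end{itemize}
Regularity \emph{with constant $k$} means that all the bounds are multiplied by $k$.
\end{definition}

We call a linear map $U$, with values in functions of $(t,x)$, \emph{thin} at scale $n$ if
\[
\sup_{t\in I}\|\zeta U(t)\|_{\HS}\les n^{1/2+C\iota}.
\]

\begin{lemma}\label{LEM:R1}
Assume \textup{(R1)} with constant $4$ at all scales, with $|I|\le\frac12$. Let $n\ge\ell^{-1/2}$, and let $q$ be $u_n$, $v_n$, or $\chi_{n'}u$ with $n'\le n$. For $w,w'$ in the unit ball of $X$, and with time restricted to $I$,
\begin{gather}
n^{-1/2}\|\zeta qw\|_{L^2}+\|\zeta q\cdot w\|_{L^2H^{-1/2}}+\|K_n(\zeta q\cdot L_n^\perp w)\|_{L^2}+\|D_n\|_{\mathcal Y_n\to X'}\les n^{C\eps},\label{p1}\\
n^{-1/2}\|\zeta qL_n^\perp w\|_{L^2}+\|(a-K_n)(\zeta q\cdot L_n^\perp w)\|_{L^2\H^{-1/2}}\les n^{-\delta/2+C\eps},\label{p2}\\
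|\jb{R_nP_Mw,P_{M'}w'}|\les n^2(MM')^{-1/3}.\label{crude}
\end{gather}
For $f\in E_{n^\iota}$, $\varphi\in\{a,\zeta\}$ and $t\in I$,
\begin{equation}\label{LLN}
\|\varphi qf\|_{L^2_x}^2\les n\|\varphi f\|_{L^2_x}^2+n^{C\iota}\|f\|_{L^2_x}^2 .
\end{equation}
Finally, let $F$ be $T_M$ or $D_M$ restricted to a subinterval of $I$, with $M\le(8n)^{1/\gamma}$. Then $\psi(\L/n^2)G^\pm F$ is thin at scale $n$, with or without damping.
\end{lemma}

\begin{proof}
Let $\wt\zeta=1$ on the support of $\zeta$. By (R1), $\|\zeta q\|_{\CC^{-1/2+3\eps}}\les n^{C\eps}$. By Lemma \ref{LEM:X}(i),
\[
\|\wt\zeta w\|_{L^2H^{1/2-2\eps}}\les1,\qquad\|\wt\zeta L_n^\perp w\|_{L^2}\les n^{-\delta/2+\eps}.
\]
When $L_n=0$, the second bound holds because $\ld\ge n^\delta$. Write $\zeta q\cdot L_n^\perp w=f_1+f_2$, where $f_1$ is the paraproduct in which $\zeta q$ has the higher frequency. Then
\[
\|f_1\|_{L^2H^{-1/2}}\les n^{-\delta/2+C\eps},\qquad\|f_2\|_{L^2}\les n^{C\eps}.
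\]
The operator $a-K_n$ is bounded on $\H^{-1/2}$, and has norm $O(n^{-\delta/2})$ from $L^2$ to $\H^{-1/2}$. The operator $K_n$ has norm $O(n^{\delta/2})$ from $\H^{-1/2}$ to $L^2$. This proves the bounds involving $K_n$, and the same splitting bounds $\zeta q\cdot w$. The other bounds in \eqref{p1}--\eqref{crude} follow from the supremum norms and Lemma \ref{LEM:X}(i). For \eqref{LLN}, write $|\chi_{n'}u|^2=\sigma_{n'}(x,x)+\wick{|\chi_{n'}u|^2}$ and use the $H^{-1}$ bound in (R1).

For the last claim, $F$ factors through $L^2(I;E_{M^\iota})$. At each time it maps each of the $n^{C\iota}$ basis vectors to a function of norm at most $n^{C\iota}$ in $H^{-1}$ with fixed compact support, to which a multiplier is then applied. By \eqref{escape}, the output frequency $M'\les n$ contributes at most $n^{C\iota}\int(M')^2\jb{M'\tau}^{-2}d\tau\les n^{C\iota}M'$ to $\|\zeta U(t)\|_{\HS}^2$.
\end{proof}

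\subsection{Growth of the linearized flow}

\begin{proposition}\label{PROP:growth}
There is $C_0$ such that the following holds for large $N$. Let $\ell$ be a level with $C_0\log N\le\ld\le N^3$. Let $|I|\le\frac12$ and $N_1\le\min(N,e^{\sqrt\ld})$. Suppose that, with constant $4$, $u$ is $(n,\ell)$-regular on $I$ for $n\le N_1$. If $N_1<N$, suppose also that it is $(n,\ell_1)$-regular on $I$ for $N_1<n\le N$, with the same constant, where $N_1^{-\eps}\le\ell_1\le1/\ld$. Then
\[
\|S(t,t')\|_{L^2\to L^2}\le N^{C\kappa}e^{\ld|t-t'|}\qquad(t,t'\in I).
\]
\end{proposition}

\begin{proof}
We multiply all potentials, and $R_n,T_n,D_n$, by $\ind_I$. Let $\ell(n)\in\{\ell,\ell_1\}$ be the level assigned to $n$. The bounds (R2) hold with $I$ in place of $J$, by square summation over $J$. For $n>N_1$, passing from the norms of level $\ell_1$ to those of level $\ell$ costs $n^{C\eps}$, and $L_n$ is the same at both levels. Let $C_1$ be large and set
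\[
\Theta=C_1\log N+\ld^{2/3},\qquad\|w\|_Z^2=\Theta\|\zeta w\|^2_{L^2(I\times\R^3)}+\ld^{-s}\|w\|_{X_s}^2,\qquad\omega_n=\Big(\frac n\ld+\frac\ld n\Big)^{\iota^7}.
\]
Implicit constants do not depend on $C_0$ or $C_1$.

\smallskip\noindent\emph{Step 1: factorization of the potential.}
We claim that
\begin{equation}\label{dec}
V_{\le N}+\beta_N=\mathcal R+\mathcal T+\mathcal T^*+\sum_{n,n'}D_nK_{nn'}D_{n'}^*+\sum_n(D_nQ_n+Q_n^*D_n^*),
\end{equation}
where $n,n'\in[\ell^{-1/2},N]$, $\mathcal T=\sum_{n^\delta>1/\ell}T_n$, and
\[
\|\mathcal R\|_{Z\to Z'}+\sup_{n,n'}\|K_{nn'}\|+\sum_n\omega_n^{-1}\|Q_n\|_{Z\to\mathcal Y_n}\les1 .
\]
Let $n_0$ be the largest dyadic number below $\ell^{-1/2}$. The coefficients of $\beta_N+V_{\le n_0}$ are $O(\Theta)$, so this term goes into $\mathcal R$. For $n>n_0$, write
\[
V_n=R_n+L_n^\perp V_n^\flat L_n^\perp+V_nL_n+L_nV_n-L_nV_nL_n .
\]
Use (R2) for frequencies up to $n^{10}$ and \eqref{crude} beyond. Since $\ld\le n^3$, we get $\|R_n\|_{Z\to Z'}\les n^{-\delta/4}$. If $L_n\ne0$, then $V_nL_n=T_n+\chi_{n^\gamma}V_nL_n$ up to a negligible error. By the $H^{-10}$ bound in (R1), $\chi_{n^\gamma}V_nL_n$ and $L_nV_nL_n$ have norm $O(n^{-1/3})$ from $Z$ to $Z'$. These terms are summable and go into $\mathcal R$.

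It remains to treat $L_n^\perp V_n^\flat L_n^\perp$. Let $n_1$ be the largest dyadic number not exceeding $\max(n_0,n^{\iota^3})$, and write
\[
v_n=u_n+2\sum_{n_1<n'<n}u_{n'}+2\chi_{n_1}u .
\]
For $n_1<n'\le n$ we have $n^\delta\le(n')^\iota$, and $L_n^\perp\zeta u_{n'}K_n=D_{n'}K_n$ up to a negligible error. This gives the last two sums in \eqref{dec}, with $Q_nw=4K_n(\zeta\chi_{n_1}u\cdot L_n^\perp w)$. If $n_1=n_0$, then $L_n=0$ and $\|Q_n\|\les\ld^{1/4+\eps}\Theta^{-1/2}\les1$. If $n_1>n_0$, then $\ld\le n^{3\iota^3}$, and only the frequencies $\les n_1$ of $w$ matter. By \eqref{p1}, $\|Q_n\|\les n^{C\eps}n_1^s\ld^{s/2}\le n^{C\eps}$, while $\omega_n\ge n^{\iota^7/2}$. This proves the claim.

Define the Hilbert space $\mathfrak Z=Z\oplus Z'\oplus\bigoplus_n\mathcal Y_n$ and the map
\[
\mathcal Bw=\big(w,\ \mathcal T^*w,\ (\omega_nD_n^*w)_n\big)\in\mathfrak Z .
\]
Since $\sum\omega_n^{-1}\les1$, \eqref{dec} says that $V_{\le N}+\beta_N=\mathcal B^*\mathcal K\mathcal B$, with $\|\mathcal K\|_{\mathfrak Z\to\mathfrak Z'}\les1$.

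\smallskip\noindent\emph{Step 2: the operator $\mathcal M=\mathcal B\chi_N^2G_0\mathcal B^*$ is small.}
We estimate its blocks, omitting $\chi_N^2$ from the notation. The same bounds hold for $G_0^*$, which covers the transposed blocks. We may assume $\Theta\le\ld$. First,
\[
\|G_0\|_{Z'\to Z}\les\Theta/\ld+o(1).
\]
Next, $T_n$ produces frequencies at least $n^\gamma$, and $\ld\le n^{2\delta}$ for the terms of $\mathcal T$. So (R2) and Lemma \ref{LEM:X}(i) give
\[
\|G_0\mathcal T\|_{Z\to Z}\les\sum_{n^\delta>1/\ell}n^{\kappa+C\eps}\big(\Theta^{1/2}n^{-\gamma/3}+n^{-\gamma s}\big)=o(1).
\]
By \eqref{escape}, $\zeta G_0\wt P_n\wt\zeta$ has norm $O((n+\ld)^{-1})$ on $L^2(I\times\R^3)$. With \eqref{LLN} and \eqref{p1}, we obtain
\[
\sum_n\omega_n\|G_0D_n\|_{\mathcal Y_n\to Z}\les\sum_n\omega_n\Big(\frac{(\Theta n)^{1/2}}{n+\ld}+n^{-s+C\eps}\Big)\les(\Theta/\ld)^{1/2}+o(1).
\]

The remaining blocks are sums of forms $\jb{Ff,G_0F'g}$, where $F$ and $F'$ are of type $T$ or $D$ and have scales $n\ge n'$. They vanish unless $n'\gtrsim n^\gamma$. Split both time variables into intervals of length $\ell(n)$.

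Consider first the pairs of intervals which are neither equal nor adjacent. If $n\ge\ell(n)^{-2/\gamma}$, they are negligible by \eqref{escape}. Otherwise $\ell(n)=\ell$, both operators are of type $D$, and $n'\sim n$. These pairs then contribute at most
\[
n^{1+C\eps}\int_\ell^\infty e^{-\ld\tau}\jb{n\tau}^{-2}d\tau\les n^{C\eps}\ell^\kappa\le n^{C\eps-\gamma\kappa/2},
\]
which beats the weights $\omega_n\omega_{n'}\le n^{C\iota^7}$.

For equal or adjacent intervals, move the damping onto $f$ and $g$, at the cost $e^{C\ld\ell(n)}$, and use (R3). This cost is $\ell^{-C\kappa}\le n^{C\kappa}$ if $n\le N_1$, and $O(1)$ otherwise. An operator of type $T$ occurs only if $\ld\le n^{2\delta}$, so the factor $\ld^s$ relating $Z$ to $X_s$ is harmless. The terms with a factor $n^{-s/2}$ therefore add up to $o(1)$. The $L^2$ parts of the exceptional norms add up to at most
\[
C\,C_*\Theta^{-1}\big(\log N+\ell^{-C\kappa}\log N_1\big)\les C_*/C_1+o(1).
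\]

\smallskip\noindent\emph{Step 3: conclusion.}
Choose $C_1$ and then $C_0$ so large that $\|\mathcal M\mathcal K\|\le\frac12$. The damped retarded propagator $G$ of the linearized equation is then given by the Neumann series
\begin{equation}\label{res}
G=G_0+G_0\chi_N\mathcal B^*\,\mathcal K(1-\mathcal M\mathcal K)^{-1}\,\mathcal B\chi_NG_0 .
\end{equation}
By (R2) and \eqref{p1}, $\|\mathcal B\|_{X\to\mathfrak Z}\le N^{C\kappa}$. So $G-G_0$ maps $(X^+)'$ to $X^+$ with norm at most $N^{C\kappa}$. We apply it to a source concentrated at time $t'$ and evaluate at time $t>t'$. The advanced propagator is treated in the same way.
\end{proof}

We also need the structure of $S$ on short intervals. Let $\mathbf SF(t)=\int_IS(t,t')F(t')dt'$.

\begin{corollary}\label{COR:cov}
In Proposition \ref{PROP:growth}, suppose that $N_1=N$ and $|I|\le4\ell$. Let $\ell^{-1/2}\le n\le N$. There is an operator $\mathbf C_n:(X^+)'\to X^+$, of norm at most $n^{-2+C\kappa}$, whose kernel on $I\times I$ is that of $\frac12\chi_{2n}\mathbf SP_n\L^{-1}$. Moreover,
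\begin{equation}\label{cov}
n^2\mathbf C_n^*=\mathbf C^0+\mathbf C^1+\sum_jU_jO_j .
\end{equation}
Here $\mathbf C^0$ is the contribution of the free flow, and
\[
\|\mathbf C^0\|\les n^{C\eps},\qquad\|\mathbf C^1\|\les n^{-s+C\kappa},\qquad\|O_j\|\les n^{C\kappa}.
\]
The sum has $O(\log n)$ terms, and each $U_j$ is thin at scale $n$. All terms produce frequencies in $[n/2,2n]$.
\end{corollary}

\begin{proof}
Up to a factor $i$ on the right, $\mathbf S$ is the difference of the retarded and advanced propagators. Insert \eqref{res} and its advanced version, and multiply on both sides by a smooth time cutoff adapted to $I$. Removing the damping costs $\ell^{-C\kappa}\le n^{C\kappa}$. The free part has norm $\les\ld^{1+2\eps}\ell\les n^{C\eps}$.

In the remaining part, the frequency cutoffs on the two sides retain only those $T_M$ and $D_M$ in $\mathcal B$ with $M\le(8n)^{1/\gamma}$. The outer factors thus have norm at most $n^{C\kappa}$. Split the right factor $\mathcal B\chi_NG_0P_n$ into its components. Since $\ld\ge(\log N)^2$, we have $\Theta\les\ld^{2/3}$. By Lemma \ref{LEM:X}(i), the $Z$ component has norm
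\[
\les\ld^{1/3}(\ld+n)^{-1/2+\eps}+n^{-s}\les n^{-s}.
\]
It gives $\mathbf C^1$. The adjoints of the other components are thin by Lemma \ref{LEM:R1}.
\end{proof}

\section{Regularity of typical trajectories}\label{SEC:prob}

Let $A_0$ be a large integer, and let $\ell_0(N)$ be the largest level not exceeding $(\log N)^{-A_0}$. We choose $A_0$ so that $\ell_0^{-\eps/2}$ dominates $(\log N)^4$ and the logarithms in Proposition \ref{PROP:static}.

\begin{proposition}\label{PROP:prob}
Outside a set of $\rho_N$-measure $e^{-(\log N)^2}$, the solution is $(n,\ell)$-regular on $[-1,1]$ for all $n\le N$ and all levels $N^{-3}\le\ell\le\ell_0(N)$.
\end{proposition}

Let $p(\ell)$ be the probability that regularity at level $\ell$ fails for some $n$, or that \eqref{st1} or \eqref{st2} fails for some $|t|\le1$. Condition (R1) follows from \eqref{st1}, and the other conditions are void for $\ell<N^{-2}$. We will prove that
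\begin{equation}\label{ind}
p(\ell)\le N^C\big(p(\ell/2)+e^{-(\log N)^3}\big),\qquad N^{-2}\le\ell\le\ell_0 .
\end{equation}
Iterating this $O(\log N)$ times proves the proposition.

Fix equal or adjacent intervals $J,J'$ of length $\ell$, and let $I=J\cup J'$. By stationarity we may assume $0\in I$. Let $\eta\in[0,1]$ be a Lipschitz function of the quantities in Definition \ref{DEF:reg} at level $\ell/2$ on $I$. We choose it equal to $1$ when they obey their bounds, and to $0$ unless they obey them with constant $2$. The norms of the levels $\ell$ and $\ell/2$ are equivalent, and the results of Section \ref{SEC:lin} apply where $\eta>0$. The \emph{good event} is the complement of the event which defines $p(\ell/2)$.

\subsection{Integration by parts}
Let $r_n=P_n\L^{-1}\chi_N\mathcal N_N(\chi_Nu)$. On the good event, \eqref{st2} and \eqref{kernel} give
\begin{equation}\label{r}
\|r_n\|_{L^\infty(I\times\R^3)}\les n^{-1/2+\eps}\qquad(n\ge\ell^{-1/2}).
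\end{equation}
The Hamiltonian $H_N$ of \eqref{trunc} satisfies $\frac12P_n\L^{-1}\nabla H_N=u_n+r_n$. Also $u(t)$ has law $\rho_N$ and determines the trajectory. So, for $\Xi(t)$ depending on the trajectory, integration by parts in $u(t)$ gives
\begin{equation}\label{ibp}
\E\jb{u_n,\Xi}=\E\big[\dv\Xi-\jb{r_n,\Xi}\big],\qquad\dv\Xi=\frac12\int_I\tr\Big(\frac{\partial\Xi(t)}{\partial u(t)}P_n\L^{-1}\Big)dt .
\end{equation}

Consider a bilinear form $\Sigma(f,g)$ on two Hilbert spaces which is a polynomial in $\chi_{2n}u|_I$. Suppose that it is written as
\[
\Sigma=B(u_n,\cdot,\cdot)-\Sigma_0,
\]
where $\Sigma_0$ and the trilinear form $B$ are polynomials of the same kind. Let $A(e,\cdot,\cdot)$ be the derivative of $\Sigma$ when the trajectory varies by $e\in X^+$. Regarding $B(\cdot,f,g)$ as a function of $(t,x)$, set
\[
\Sigma_1=\dv B-\Sigma_0-B(r_n,\cdot,\cdot),\qquad\wt B(e,\cdot,\cdot)=B(\mathbf C_n^*e,\cdot,\cdot).
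\]
For a trilinear form on Hilbert spaces, define
\[
\tn A=\max\Big(\sup_{\|g\|\le1}\|A(\cdot,\cdot,g)\|_{\HS},\ \sup_{\|f\|\le1}\|A(\cdot,f,\cdot)\|_{\HS}\Big).
\]

\begin{lemma}\label{LEM:stein}
Suppose that $\|\Sigma\|_{\HS}+\|\Sigma_1\|+\tn A+\tn B\le N^C$ where $\eta>0$. Let $\vartheta\ge1/N$, and suppose that on the good event
\[
\|\Sigma_1\|\le\vartheta/100,\qquad\tn A\,\tn{\wt B}\le\vartheta^2(\log N)^{-4}.
\]
Then $\rho_N(\|\Sigma\|>\vartheta)\le N^C\big(p(\ell/2)+e^{-(\log N)^3}\big)$.
\end{lemma}

\begin{proof}
By monotone convergence, we may restrict $f$ and $g$ to finite dimensional spaces of smooth functions. We normalize $\vartheta=1$, and replace each matrix $\Sigma$ by the symmetric matrix $\left(\begin{smallmatrix}0&\Sigma\\\Sigma^*&0\end{smallmatrix}\right)$. Let $e_k$ be an orthonormal basis of $X^+$ and $e_k^*$ the dual basis. The matrices $A_k=A(e_k)$ and $B_k=\wt B(e_k^*)$ satisfy $\|\sum A_k^2\|\le\tn A^2$ and $\|\sum B_k^2\|\le\tn{\wt B}^2$.

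Let $m=\lceil(\log N)^3\rceil$, $z=\tr\Sigma^{2m}$ and $\Psi=\Sigma^{2m-1}/(1+z)$. We apply \eqref{ibp} with $\Xi=\eta\tr(B\Psi)$. A variation of $u(t)$ is propagated by $S(\cdot,t)$, so the chain rule gives
\[
\E\frac{\eta z}{1+z}=\E\,\eta\tr(\Sigma_1\Psi)+\E\,\eta\sum_k\tr\big(B_k\,\Psi'[A_k]\big)+O\big(N^Cp(\ell/2)\big).
\]
The last term comes from the derivative of $\eta$, which vanishes almost everywhere on the good event. Elsewhere we use that $\eta$ is $N^C$-Lipschitz in $u\in L^\infty(I;L^2)$, that $\mathbf S$ has norm at most $N^C$ by \eqref{res}, and that $\tr|\Psi|\le N^C$ by \eqref{tr} below.

Let $v=\tn A\,\tn{\wt B}$. In an eigenbasis of $\Sigma$, the inequalities of Young and Cauchy--Schwarz give
\begin{gather*}
\Big|\sum_k\tr(B_k\Sigma^jA_k\Sigma^{2m-2-j})\Big|\le v\tr\Sigma^{2m-2},\\
\Big|\sum_k\tr(B_k\Sigma^{2m-1})\tr(A_k\Sigma^{2m-1})\Big|\le v\big(\tr|\Sigma|^{2m-1}\big)^2\le vz\tr\Sigma^{2m-2}.
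\end{gather*}
The sum over $k$ is therefore at most $4mv\tr\Sigma^{2m-2}/(1+z)$. Separating the eigenvalues of modulus less than $\frac12$, we have
\begin{equation}\label{tr}
\tr|\Sigma|^{2m-i}\le4z+4^{2-m}\|\Sigma\|_{\HS}^2,\qquad i=1,2 .
\end{equation}
On the good event, $4(\|\Sigma_1\|+4mv)\le\frac12$. We absorb the corresponding terms in the left-hand side and get $\E[\eta z/(1+z)]\le N^C(p(\ell/2)+4^{-m})$. Finally, $\|\Sigma\|>1$ implies $z>1$.
\end{proof}

\subsection{Proof of \eqref{ind}}
If $n\le\ell^{-2/3}$, then $\ld\ge n^{3/2}$. The supremum norms in (R1) show that $R_n$, $T_n$ and $D_n$ have norm $O(n^{-1/5})$, and the operators of smaller scale have norm $O(1)$. Since $\|\ind_IG^\pm\ind_I\|_{X'\to X}\le\ell^{-C\kappa}$, (R2) and (R3) follow.

From now on $n>\ell^{-2/3}$, and we apply Lemma \ref{LEM:stein} three times. Its polynomial bounds will be clear from the estimates below, except for $\|\Sigma\|_{\HS}$. For this we restrict $R_n$ to frequencies at most $n^{10}$, as \eqref{crude} allows. All forms then act on $N^C$ spatial modes. They either have a bounded kernel in time, or are local in time with bounded coefficients. In the latter case they are Hilbert--Schmidt because $\frac12-\eps>\frac14$.

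\smallskip\noindent\emph{Step 1: the operator $R_n$.}
Take $\Sigma=\ind_JR_n$. Up to bounded multipliers acting on $e$, the forms $A$ and $B$ are sums of
\[
\int_J(\Lambda-\Lambda_n^\flat)(\chi_{2n}e,q,L_n^\perp w,L_n^\perp w')\,dt,\qquad q\in\{u_n,v_n\}.
\]
By symmetry it suffices to fix $w'$ with $\|w'\|_X\le1$. Omitting the multipliers, the integrand is
\[
\jb{ew,aqw'}+2\jb{\zeta e\cdot w,(a-K_n)(\zeta q\cdot w')}-2\jb{\zeta e\cdot w',K_n(\zeta q\cdot w)} .
\]
By Lemma \ref{LEM:X}(ii) and \eqref{p2}, the first two terms have Hilbert--Schmidt norm $\les n^{1-\delta/2+C\eps}$ in $(e,w)$. Here we use that $\zeta$ maps $\H^{-1/2}$ to $\dot H^{-1/2}$. By Lemma \ref{LEM:X}(iii) and \eqref{p1}, the third has norm $\les n^{C\delta}$. Corollary \ref{COR:cov} now gives
\[
\tn A\,\tn{\wt B}\les n^{-\delta+C\kappa}.
\]
The term $\dv B$ is the $\mu$-mean of $(\Lambda-\Lambda_n^\flat)(u_n,v_n,\cdot,\cdot)$. The mean of $\Lambda$ cancels the Wick constant $\Sigma_0$. The mean of $\Lambda^\flat_n$ is $O(n^{3\delta-2})$, by \eqref{kernel} and Schur's test. By \eqref{r} and Lemma \ref{LEM:X}(i), $\|B(r_n,\cdot,\cdot)\|\les n^{-\delta+C\eps}$. So Lemma \ref{LEM:stein} applies with $\vartheta=\frac12n^{-\delta/3}$.

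\smallskip\noindent\emph{Step 2: derivatives of $T_n$ and $D_n$.}
Let $F$ be $\ind_JT_n$ or $\ind_JD_n$, and let $f$ be a unit vector in its domain. Let $M_f:X^+\to X'$ be obtained from $Ff$ by dropping the Wick constant and replacing a factor $u_n$ or $v_n$ by $\chi_{2n}e$. Apart from the frequency cutoffs, it has the form
\begin{equation}\label{M}
e\mapsto\varrho_fe+\varsigma_f\bar e,\qquad\varrho_f\ \text{real-valued}.
\end{equation}
For $T_n$ we have $\varrho_f=2a\,q\cdot\chi_{n^\delta}f$ and $\varsigma_f=aq\,\chi_{n^\delta}f$, where $q$ is the other factor. For $D_n$ we have $\varrho_f=\zeta f$ and $\varsigma_f=0$. Lemma \ref{LEM:X}(ii) and (iii), with \eqref{p1}, give
\begin{gather}
\|M_f\|_{\HS}\les n^{1+C\eps},\label{a}\\
\|(e,f)\mapsto\jb{M_fe,w}\|_{\HS}\les n^{1/2+C\iota}\|w\|_X .\label{b}
\end{gather}
The functions $\varrho_f$ and $\varsigma_f$ have norm $\les n^{1/2+C\iota}$ in $L^2_tL^\infty_x$. The composition of \eqref{M} with a thin map thus has Hilbert--Schmidt norm $\les n^{1+C\iota}$ into $L^2_{t,x}$. If we then keep only the frequencies above $n^\gamma$, the dual of Lemma \ref{LEM:X}(i) gains $n^{-\gamma/2+\eps}$. Hence, for $U_j$ as in \eqref{cov} and $F'$ as in (R3),
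\begin{equation}\label{c}
\|M_fU_j\|_{\HS}+\|\wt P_nM_f^*\chi_N^2G^\pm F'\|_{\HS}\les n^{1-\gamma/2+C\iota}.
\end{equation}
The bounds \eqref{a} and \eqref{b}, with the same right-hand sides, also hold for the operators of scale $n'\le n$.

\smallskip\noindent\emph{Step 3: the operator $T_n$.}
Take $\Sigma=\ind_JT_n$ and $B(e,f,w)=\jb{M_fe,w}$. By \eqref{a} and \eqref{b}, $\tn A+\tn B\les n^{1+C\eps}$. When $w$ is fixed, we estimate $\wt B$ by \eqref{b}. When $f$ is fixed, we use \eqref{cov}, with \eqref{a} for $\mathbf C^0+\mathbf C^1$ and \eqref{c} for the thin terms. This gives $\tn{\wt B}\les n^{-1+C\eps}$. Here $\dv B=\Sigma_0$, and \eqref{r} gives, for both types of operator,
\begin{equation}\label{d}
\|M_fr_n\|_{X'}\les n^{-\gamma/2+C\eps}.
\end{equation}
So Lemma \ref{LEM:stein} applies with $\vartheta=n^\kappa$.

\smallskip\noindent\emph{Step 4: the forms \eqref{loop}.}
Let $\Sigma$ be the form \eqref{loop}, and $B(e,f,g)=\jb{M_fe,\chi_N^2G^\pm F'g}$. Where $\eta>0$, the operators $F$ and $F'$ have norm at most $n^{C\kappa}$. So \eqref{a} and \eqref{b} give $\tn A\les n^{1+C\kappa}$, while \eqref{b} and \eqref{c} give $\tn{\wt B}\les n^{-1-\gamma/2+C\iota}$. The product is $O(n^{-\gamma/3})$. By \eqref{d}, so is $B(r_n,\cdot,\cdot)$.

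It remains to estimate $\dv B-\Sigma_0$. The derivative of the factor $v_n(t)$ in $M_f$ cancels $\Sigma_0$. Let $M'_g$ be the derivative of $F'g$ with respect to the trajectory. What is left is
\[
\tr\big(M_f^*\chi_N^2G^\pm M'_g\mathbf C_n\big),
\]
the Hilbert--Schmidt pairing of $M_f\mathbf C_n^*$ with $\chi_N^2G^\pm M'_g$. Insert \eqref{cov}. By \eqref{a} and \eqref{c}, $\mathbf C^1$ contributes $O(n^{-s+C\kappa})$ and the thin terms contribute $O(n^{-\gamma/3})$.

The free term vanishes unless $n'\ge n/2$. We compute it from \eqref{M}, using that a complex antilinear operator has real trace zero. With $\tau=t-t'$, it is a sum of boundedly many terms of the forms
\[
n^{-2}\iint\varrho_f(t,x)\operatorname{Im}(A_\tau\overline{B_\tau})(x,y)\,\varrho_g(t',y),\qquad
n^{-2}\operatorname{Im}\iint\overline{\varsigma_f(t,x)}\,(A_\tau B_\tau)(x,y)\,\varsigma_g(t',y),
\]
integrated over $t\in J$, $t'\in J'$ and $\pm\tau>0$. Here $B_\tau$ comes from $\mathbf C^0$ and $A_\tau$ from $G^\pm$. The imaginary part in the first term is the essential cancellation. It is due to the factor $i$ in $G^\pm$ and to the fact that $\varrho_f$ and $\varrho_g$ are real.

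The kernels are as in Lemma \ref{LEM:disp}, except that $A_\tau$ may contain an additional part of frequency at most $2n^\gamma$. That part gives products of norm $O(n^{3\gamma}\|B_\tau\|)$, which are harmless. By \eqref{pair2}, the free term is at most
\[
Cn^{-1}\|(\varrho_f,\varsigma_f)\|_{L^2(I\times\R^3)}\|(\varrho_g,\varsigma_g)\|_{L^2(I\times\R^3)} .
\]
If one of the operators is of type $D$, this is $O(n^{-1/3})$. For type $T$, \eqref{LLN} and \eqref{kernel} give
\[
\|(\varrho_f,\varsigma_f)\|^2_{L^2(I\times\R^3)}\les n\|\zeta f\|^2_{L^2(I\times\R^3)}+n^{C\iota}\|f\|_{X_s}^2 .
\]
The constants in the last two displays do not depend on $C_*$. We fix $C_*$ so large that the free term is at most $\|f\|_n\|g\|_n/200$ in the exceptional case. Lemma \ref{LEM:stein} then applies in that case with the norms $\|\cdot\|_n$ and $\vartheta=1$, since $\|f\|_{X_s}\le n^{s/4}\|f\|_n$. In all other cases it applies with $\vartheta=n^{-s/2}$.

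A union bound over the scales and the intervals proves \eqref{ind}, and hence Proposition \ref{PROP:prob}. \qed

\section{Convergence of the flows}\label{SEC:conv}

We call a quantity \emph{small} if it is at most $e^{-(\log N)^c}$ for some $c>0$ and all large $N$. The sum of a small sequence over the dyadic $N'\ge N$ is small. By Theorem \ref{THM:measure}, we can fix random variables $u_0$ and $u_{0,N}$, with laws $\rho$ and $\rho_N$, such that
\begin{equation}\label{coupling}
\mathbb P(\Pi_Nu_{0,N}\ne\Pi_Nu_0)\les N^{-1/3}.
\end{equation}
Write $u^N(t)=\Phi_t^Nu_{0,N}$. Set $\ell_1=\ell_0(N)^2$ and $N_1=\ell_1^{-1/\eps}$, so that $N_1\lea1$.

A sequence of levels $\ell_N\ge\ell_0(N)$, with parameters $\ld_N\ge C_0\log N$, is \emph{admissible} if the following holds outside an event of small probability: $u^N$ is $(n,\ell_N)$-regular on $[-1,1]$ with constant $2$, for all $n\le N_1$.

\subsection{Comparison of two cutoffs}

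\begin{proposition}\label{PROP:compare}
Let $\ell_N$ be admissible. Let $T=T_N\le\frac1{20}$ satisfy $T\ge\max(\ell_N,\ell_{2N})$ and $T\max(\ld_N,\ld_{2N})\le\kappa\log N$. Then
\[
\sup_{|t|\le T}\|u^N(t)-u^{2N}(t)\|_{\H^{-\alpha}}
\]
is small outside an event of small probability. Moreover, for $|t|\le T$, each Hermite coefficient of $u^N(t)$ differs from a function of $\Pi_Nu_{0,N}$ by an error which is small in $L^2$.
\end{proposition}

\begin{proof}
Let $K\le N^\kappa$, and let $h(u)=\jb{u,e}$ for a unit vector $e\in E_K$. Steps 1 and 2 apply to both cutoffs. We write them for $N$.

\smallskip\noindent\emph{Step 1: a regular solution of the Liouville equation.}
Let $I$ be the smallest union of intervals of level $\ell_N$ which contains $[-2T,2T]$. As in Section \ref{SEC:prob}, let $\eta$ be a cutoff which equals $1$ when the hypotheses of Proposition \ref{PROP:growth} hold on $I$ with constant $2$, and $0$ unless they hold with constant $4$. By admissibility and Proposition \ref{PROP:prob}, $\rho_N(\eta\ne1)\le p$ with $p$ small. Where $\eta>0$, we have $\|S(t,t')\|\le N^{C\kappa}$ on $I\times I$.

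We take $\eta$ to be a product of two factors. The first involves the scales $n\le N_1$, and has Lipschitz constant $\lea1$ as a function of $u\in L^\infty(I;L^2)$. The second has Lipschitz constant $N^C$, but equals $1$ outside a set of measure $e^{-(\log N)^2}$. So $|\nabla\eta|\le N^C$ everywhere, and $|\nabla\eta|\le N^{C\kappa}$ outside this set.

Let $\theta$ be a smooth probability density on $\R$ at scale $N^{-\kappa}$, supported in $[-N^{-\kappa},N^{-\kappa}]$. Set
\[
F_t=\int\theta(\tau)\,(\eta h)\circ\Phi^N_{t+\tau}\,d\tau,\qquad|t|\le T.
\]
Where $\eta\circ\Phi^N_{t+\tau}>0$, we have $\|D\Phi^N_{t+\tau}\|\le N^{C\kappa}$. By invariance and \eqref{st2},
\begin{gather}
\|F_t\|_{L^2(\rho_N)}+\|\nabla F_t\|_{L^2(\rho_N)}+\|\partial_tF_t\|_{L^2(\rho_N)}\le N^{C\kappa},\label{F1}\\
\|F_t-h\circ\Phi_t^N\|_{L^2(\rho_N)}\lea K^4(p^{1/4}+N^{-\kappa}).\label{F2}
\end{gather}
The three functions in \eqref{F1} are also bounded by $N^C$. Let $\{G,F\}=\frac12\jb{\nabla G,i\nabla F}$. Then $\partial_tF_t=\{H_N,F_t\}$, and an integration by parts gives
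\begin{equation}\label{KMS}
\E_{\rho_N}[G\,\partial_tF_t]=\E_{\rho_N}\{G,F_t\}
\end{equation}
for locally Lipschitz $G$ such that $G$ and $\nabla G$ have polynomial growth.

\smallskip\noindent\emph{Step 2: projection on the low modes.}
Condition on $\Pi_Nu$, with the same $\Pi_N$ for both cutoffs. Denote the conditional expectation by $\E_*$, and let $f_t=\E_*F_t$. Since $|\phi|^4$ is convex, $\nabla^2W_N\ge-CN$. The conditional Hamiltonian therefore has Hessian at least $N^2$. The Brascamp--Lieb inequality \cite{BL} gives $\operatorname{Var}_*G\le N^{-2}\E_*|\nabla G|^2$. Differentiating the conditional density, we find
\[
\nabla f_t=\E_*\Pi_N\nabla F_t-\Cov_*(\Pi_N\nabla W_N,F_t).
\]
In each direction, the covariance is at most $N^{-2}(\E_*\|\nabla^2W_N\|^2)^{1/2}(\E_*|\nabla F_t|^2)^{1/2}$. By \eqref{st1}, $\|\nabla^2W_N\|\lea N$ outside a set of measure $O(N^{-\infty})$. Hence
\begin{equation}\label{grad}
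\|\nabla f_t-\E_*\Pi_N\nabla F_t\|_{L^2(\rho_N)}\le N^{-1+C\kappa}.
\end{equation}
By uniform convexity, the conditional moments of $\Pi_{2N}u$ are bounded by powers of $N+\|\Pi_Nu\|_{L^2}$. The same is thus true of $f_t$, $\partial_tf_t$ and $\nabla f_t$, and Corollary \ref{COR:marg} applies to their products.

\smallskip\noindent\emph{Step 3: duality.}
Use one prime for the cutoff $N$ and two for $2N$. By Corollary \ref{COR:marg}, \eqref{F1} and \eqref{grad}, the functions $f_t'$, $f_t''$ and their derivatives have $L^2$ norm at most $N^{C\kappa}$ under both measures. Both depend only on $\Pi_Nu$, so \eqref{KMS} and \eqref{grad} give
\[
\E'[f_t''\partial_tf_t']=\E'\{f_t'',f_t'\}+O(N^{-1/2}),\qquad\E''[f_t'\partial_tf_t'']=\E''\{f_t',f_t''\}+O(N^{-1/2}).
\]
Replace $\E''$ by $\E'$ in the second identity, using Corollary \ref{COR:marg}, and add. The brackets cancel, and we get $|\partial_t\E'[f_t'f_t'']|\les N^{-1/4}$. By Jensen's inequality and invariance, it follows that
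\[
\E'|f_t'-f_t''|^2\le\E'(F_0')^2+\E''(F_0'')^2-2\E'[f_0'f_0'']+CN^{-1/4}\lea K^C(p^{1/4}+N^{-\kappa}).
\]
In the last step we used \eqref{F2} to replace each expectation by $\E'h^2$. The Brascamp--Lieb inequality also gives $\|F_t-f_t\|_{L^2}\le N^{-1/2}$ for both cutoffs. Together with \eqref{F2}, this proves the last claim of the proposition. Using also \eqref{coupling}, we obtain
\[
\mathbb P\big(|h(u^N(t))-h(u^{2N}(t))|>K^{-10}\big)\lea K^C(p^{1/4}+N^{-\kappa}).
\]
Choose $K=(p+N^{-1})^{-c}$ with a sufficiently small $c>0$. Then $1/K$ is small, and we can sum this bound over a basis of $E_K$ and a time grid of mesh $K^{-10}$. By \eqref{st2}, both solutions satisfy $\|\partial_t\Pi_Ku\|_{L^2}\lea K^4$ and $\|(1-\Pi_K)u\|_{\H^{-\alpha}}\lea K^{2-\alpha}$. This proves the first claim.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main}}
By Proposition \ref{PROP:prob}, $\ell_0(N)$ is admissible. We now enlarge the level in finitely many steps.

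\begin{lemma}\label{LEM:improve}
Let $B\ge1$, and suppose that a sequence of levels $\sim(\log N)^{-B}$ is admissible. Then so is every sequence with $\ell_0(N)\le\ell_N\le\frac12(\log N)^{1/2-B}$ and $\ld_N\ge C_0\log N$.
\end{lemma}

\begin{proof}
Proposition \ref{PROP:compare} applies to the given sequence with $T_N=(\log N)^{1/2-B}$, which decreases with $N$. Let $N^*\le N$ be the largest cutoff with $\ell_0(N^*)\ge\ell_N$. Then
\[
\log N^*\sim\ell_N^{-1/A_0}\ge(\log N)^{1/(2A_0)} .
\]
So a quantity which is small for $N^*$ is small for $N$, and $N^*\gg N_1$.

By Proposition \ref{PROP:prob}, $u^{N^*}$ is $(n,\ell_N)$-regular for all $n\le N_1$, outside an event of small probability. Sum Proposition \ref{PROP:compare} over the cutoffs from $N^*$ to $N$. We find that $\chi_{2N_1}(u^N-u^{N^*})$ is small in $L^\infty([0,2\ell_N];L^2)$, again outside an event of small probability.

For $n\le N_1$, the quantities in Definition \ref{DEF:reg} are the same functions of the trajectory for both cutoffs. On the set where (R1) holds with constant $2$, their Lipschitz constants and the inverses of their bounds are $\lea1$. Hence $u^N$ is $(n,\ell_N)$-regular on $[0,2\ell_N]$ with constant $2$. Stationarity and a union bound finish the proof.
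\end{proof}

We apply Lemma \ref{LEM:improve} successively with $B=A_0,A_0-\frac14,\dots,1$. The last application gives an admissible sequence with $C_0\log N\le\ld_N\le3C_0\log N$. Proposition \ref{PROP:growth} then gives \eqref{key}, and Proposition \ref{PROP:compare} applies with a time $T=t_0>0$ which does not depend on $N$.

By the Borel--Cantelli lemma, $u^N$ converges almost surely in $C([-t_0,t_0];\H^{-\alpha})$. By \eqref{coupling} and the last claim of Proposition \ref{PROP:compare}, the limit is a measurable function $\Phi(u_0)=(\Phi_tu_0)_{|t|\le t_0}$ of $u_0$, and $\Phi_0u_0=u_0$. In particular, the joint law of $(u_{0,N},u^N)$ converges to that of $(u_0,\Phi(u_0))$. This statement does not depend on the coupling.

Now let $u_{0,N}\to u_0$ be any sequence as in Theorem \ref{THM:main}(i). The laws of $(u_0,\Phi(u_0),u_{0,N},u^N)$ are tight. Under any limit, the first and third components agree, and the second and fourth are their images under $\Phi$. Hence $u^N\to\Phi(u_0)$ in probability on $[-t_0,t_0]$.

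The random variables $u^N(\pm t_0)$ have laws $\rho_N$ and converge in probability, so the same conclusion applies to them. Iterating, we define $\Phi_t$ for all $t$ and obtain (i). Since $u^N(t)$ has law $\rho_N$, its limit $\Phi_tu_0$ has law $\rho$. Finally, we apply (i) to the data $u^N(t')$ and pass to the limit in $\Phi^N_{t+t'}=\Phi^N_t\circ\Phi^N_{t'}$. This proves (ii). \qed

\end{document}
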